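\documentclass[11pt,reqno]{amsproc}
\usepackage{amsmath,amsthm,amssymb,times}
\usepackage[margin=0.9in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\cB}{\mathcal B}
\newcommand{\bb}{{\boldsymbol\beta}}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}

\begin{document}

\title[Finite time vacuum formation]{Finite time vacuum formation for equations of\\ compressible fluids with degenerate viscosity}
\author{Claude}
\date{Autonomous unpublished manuscript}

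\begin{abstract}
We show that smooth periodic solutions of the unforced one-dimensional barotropic Navier-Stokes equations can form a vacuum in finite time from strictly positive density. For every pair $1<\gamma<\alpha$ we construct a smooth viscosity comparable to $\rho^\alpha$, and a smooth pressure with derivative comparable to $\rho^{\gamma-1}$, for which this happens. For $\gamma>1$ these are exactly the exponents left out of the unconditional global existence theory for power laws. Our laws differ from pure powers by bounded oscillating factors. The proof produces a hierarchy of scales in which each collision of two fronts leaves a smaller and faster copy of the initial state. As an application, we show that the shallow water exponent $\alpha=1$ is the exact threshold up to which viscosity prevents vacuum for all laws of this class with $\gamma>1$.
\end{abstract}

\maketitle

\section{Introduction}

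We study the motion of a viscous barotropic fluid on the circle $\T$, governed by
\begin{align}
&\partial_t\rho+\partial_x(\rho u)=0,\label{e:mass}\\
&\partial_t(\rho u)+\partial_x(\rho u^2)=-\partial_xp(\rho)+\partial_x(\mu(\rho)\partial_xu),\label{e:mom}\\
&(\rho,u)|_{t=0}=(\rho_0,u_0)\in C^\infty(\T),\qquad \min\rho_0>0.\label{e:data}
\end{align}
The viscosity $\mu$ and the pressure $p$ are smooth on $(0,\infty)$, with $\mu>0$ and $p'>0$. The standard examples are
\begin{equation}\label{e:power}
\mu(\rho)=c_\mu\rho^\alpha,\qquad p(\rho)=c_p\rho^\gamma ,
\end{equation}
among them viscous shallow water, where $\alpha=1$ and $\gamma=2$. For these laws with $\gamma>1$, a solution stays smooth for as long as its density stays away from zero. This was shown by Constantin, Drivas, Nguyen and Pasqualotto \cite{CDNP}, and by Constantin, Drivas and Shvydkoy \cite{CDS}, whose hierarchy of entropies also covers non-local dissipation. Global regularity thus comes down to whether a vacuum can form.

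Earlier work has ruled out vacuum in more and more cases. Constant viscosity was treated by Kanel' \cite{Kanel}, and for weak solutions by Hoff and Smoller \cite{HS}. Mellet and Vasseur \cite{MV} used the Bresch-Desjardins entropy \cite{BD} to handle general viscosities bounded below by $c\rho^\alpha$ near vacuum, with $\alpha<\frac12$. In \cite{CDS} the density is bounded below for $\alpha<\frac12$ and any increasing pressure. Haspot \cite{H} reached $\alpha\le1$. Larger exponents were treated in \cite{CDNP,KV} under a sign condition on the initial stress. The most complete result, stated on the line, is due to Burtea and Haspot \cite{BH}: for the laws \eqref{e:power} with $\alpha>\frac12$ and
\begin{equation}\label{e:BH}
\gamma\ge\max\{1,\alpha\},
\end{equation}
smooth non-vacuous solutions are global. Recently Pescatore \cite{Pes} removed the restriction $\gamma\ge\alpha$ in the presence of a sufficiently strong friction. In three dimensions, singularities with unbounded density are known \cite{MRRS,CLZ}. We know of no earlier example of a singularity for \eqref{e:mass}--\eqref{e:data} with any positive viscosity and increasing pressure.

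We give such examples, among laws which have the size of \eqref{e:power} and obey the same derivative bounds. We write $(\mu,p)\in\cC(\alpha,\gamma)$ if
\begin{equation}\label{e:class}
\mu(\rho)=\rho^\alpha\,m_1(\log\rho),\qquad p'(\rho)=\rho^{\gamma-1}\,m_2(\log\rho),\qquad p(0+)=0,
\end{equation}
where $m_1,m_2\in C^\infty(\R)$ are bounded together with all their derivatives, and $\inf m_1>0$, $\inf m_2>0$. Our main result is the following.

\begin{theorem}[Vacuum Formation]\label{t:main}
Let $1<\gamma<\alpha$. There exist $(\mu,p)\in\cC(\alpha,\gamma)$ and data \eqref{e:data} such that the smooth solution of \eqref{e:mass}--\eqref{e:mom} has a finite maximal time of existence $T^*$. The density is bounded above on $[0,T^*)$, and
\[
\liminf_{t\to T^*}\ \min_{x\in\T}\rho(x,t)=0 .
\]
\end{theorem}

Thus, for $\gamma>1$, global regularity fails in $\cC(\alpha,\gamma)$ for every pair of exponents outside \eqref{e:BH}. In particular, no argument which uses only the size of the laws and of their derivatives can enlarge the range of \cite{BH}.

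\begin{remark}
The factors $m_1,m_2$ in our examples oscillate with large amplitude. The viscosity is not monotone, and the pressure, although strictly increasing, is not a convex function of $1/\rho$. Whether the pure powers \eqref{e:power} with $\gamma<\alpha$ allow vacuum formation is not decided here. The last step of the proof is by contradiction, so it does not locate the first vacuum point.
\end{remark}

Our second result shows that oscillating factors alone do not cause breakdown. Its proof is a short adaptation of the arguments of \cite{H,BH}.

\begin{theorem}[Global Existence]\label{t:global}
Let $\alpha\ge0$, $\gamma>1$, $\gamma\ge2\alpha-1$ and $(\mu,p)\in\cC(\alpha,\gamma)$. Then all data \eqref{e:data} give rise to global smooth solutions without vacuum.
\end{theorem}

For oscillating laws the range $1<\alpha\le\gamma<2\alpha-1$ is left open. The two theorems nevertheless determine how fast the viscosity may degenerate if it is to prevent vacuum whatever the pressure exponent.

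\begin{corollary}
Let $\alpha\ge0$. Solutions of \eqref{e:mass}--\eqref{e:data} are global for all data, all $\gamma>1$ and all $(\mu,p)\in\cC(\alpha,\gamma)$ if and only if $\alpha\le1$.
\end{corollary}

The mechanism involves the first two quantities in the hierarchy of \cite{CDS},
\[
X=u+\frac{\mu(\rho)\rho_x}{\rho^2},\qquad Y=\frac{X_x}{\rho}.
\]
The maximum of $1/\rho$ grows at a rate no larger than $\max Y$, and without pressure $Y$ is transported. So a singularity requires the pressure to amplify $Y$ again and again. We take a viscosity which is small except on thin bands of densities, where it is very large. Fluid that expands into a band moves as a rigid block, and it leaves the band only after absorbing a fixed impulse of tension. We start from two expanding layers with fluid at rest between them. Each layer grows into a block, and the inner edges of the blocks advance through the resting fluid until they collide. A small steep variation of the pressure inside the band creates a prescribed profile of $Y$ just behind each edge. The impulse of the collision then carries the central fluid across the rest of the band so quickly that this profile is frozen in. We prescribe it to be a copy of the initial one.

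Rigid zones which remember past stress are known in large viscosity limits of congested flows, see Lefebvre-Lepot and Maury \cite{LM} and Perrin \cite{Per}. The plan of designing an equation so that a state reproduces itself on a smaller scale follows Tao \cite{Tao}. We also use the velocity potential familiar from one-dimensional viscoelasticity \cite{And,Pego}, and the time integration which turns a Hele-Shaw flow into an obstacle problem \cite{EJ}.

\section{Hierarchy of Scales Method}\label{s:method}

Let $y$ be the Lagrangian mass coordinate and $v=1/\rho$. Set
\[
\nu(v)=\frac{\mu(1/v)}{v},\qquad K(v)=\int^v\nu,\qquad \tau(v)=\mathrm{const}-p(1/v),\qquad A=\frac{d\tau}{dK}=\frac{\rho p'(\rho)}{\mu(\rho)}>0 .
\]
Since $K$ is increasing, we regard these as functions of either $v$ or $K$, and we write $A_K=dA/dK$. The equations become $v_t=u_y$, $u_t=(\tau+K_t)_y$. Hence there is a potential $W$ with $W_y=u$ and $W_t=\tau+K_t$. With $\Xi=W-K$, the system reads
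\begin{equation}\label{e:pot}
v_t=W_{yy},\qquad W=\Xi+K,\qquad \Xi_t=\tau .
\end{equation}
In these variables $X=\Xi_y$, $Y=\Xi_{yy}$ and $K_y=u-X$. We will use three consequences of \eqref{e:pot}:
\begin{align}
W_t&=\nu W_{yy}+\tau,\label{e:W}\\
v_t&=K_{yy}+Y,\label{e:v}\\
\partial_t\Big(Y-\int^vA\,dv\Big)&=A_K(u-X)^2-AY .\label{e:Y}
\end{align}
The last follows from $Y_t=\tau_{yy}=A_KK_y^2+A(v_t-Y)$. It is the equation for the effective pressure of \cite{BH}. The length of the circle plays no role, since dilating $x$ and $t$ by the same factor only multiplies $\mu$ by a constant.

We first choose the profile to be reproduced. Let $\kappa>0$ be small. Fix an even non-negative $Y_*\in C_c^\infty(\R)$, with $\Xi_*''=Y_*$ and $\Xi_*(0)=\Xi_*'(0)=0$, such that
\begin{enumerate}
\item[(Y1)] $Y_*$ vanishes on $[0,\frac14]$, is non-decreasing on $[0,0.9]$, and is positive on $(\frac14,200]$;
\item[(Y2)] $Y_*\le\kappa$ on $[0,0.9]\cup[1.1,43]$, and $|\Xi_*(y)-2(|y|-1)_+|\le\kappa$ for $|y|\le43$;
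\item[(Y3)] $\int_0^{44}Y_*\,dy\ge1000$.
\end{enumerate}
For $y\geq0$ one may take a narrow bump of mass $2$ at $y=1$, a large bump in $(43,44)$, and a tiny background. Next, for a large number $R$, put
\begin{equation}\label{e:scales}
q=R^{\frac{1-\gamma}2},\qquad \theta=R^{\gamma-\alpha},\qquad \la=\frac{q\theta}R,\qquad\text{so that}\qquad q\la=R^{-\alpha},\qquad \frac{q\la}\theta=R^{-\gamma}.
\end{equation}
From one level of the hierarchy to the next, volume, velocity, time and mass are multiplied by $R$, $q$, $\theta$ and $\la$. The assumption $1<\gamma<\alpha$ says precisely that $q\to0$ and $\theta\to0$ as $R\to\infty$.

Two more small parameters, $\eta$ and $\de$, will appear. The order of choice is
\[
\kappa,\quad Y_*,\quad R,\quad \eta,\quad \de ,
\]
and each number is sufficiently small (or large, for $R$) in terms of $\alpha,\gamma$ and what precedes it. The constants in $O(\kappa)$ are numerical. Other constants $C$ and $O(\cdot)$ may depend on $Y_*$, and $C_R$ may depend also on $R,\alpha,\gamma$. No constant depends on $\eta$, on $\de$, on the sequence $\bb$ below, or on the solution.

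We now define the viscosity. Let
\[
w=v-\frac1{R-1},\qquad h=1.95 .
\]
The map $v\mapsto v/R$ corresponds to $w\mapsto(w-1)/R$. Choose a smooth $\nu>0$ on $(0,\infty)$ with $\nu(Rv)=R^{-1-\alpha}\nu(v)$ and
\begin{equation}\label{e:nu}
\nu=\de\ \text{ for }\tfrac18\le w\le\tfrac78,\qquad \nu=\frac1\de\ \text{ for }1-h\de\le w\le1,\qquad \int_0^{1-h\de}\nu\,dw=\de .
\end{equation}
Normalize $K=0$ at $w=1-h\de$. Then $K=-\de$ at $w=0$, $K=h$ at $w=1$, and
\begin{equation}\label{e:Kscale}
K(Rv)=h+q\la\,(K(v)+\de).
\end{equation}
We call $\{0\le K\le h\}$ \emph{the band}. There $\nu=1/\de$ and $dv=\de\,dK$.

The pressure depends on a sequence $\bb=(\beta_n)\in\cB=[0.9,1.1]^{\mathbb Z}$. Fix a smooth non-decreasing $\chi$ with $\chi(K)=1$ for $K\le\la/4$ and $\chi(K)=1/\theta$ for $K\ge\la/2$. Put
\[
A^\beta(K)=\frac q\la\,Y_*\Big(\frac{K_+}{\beta\la}\Big)+\de^3\chi(K),
\]
and define
\begin{equation}\label{e:A}
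A(v)=\theta^{-n}A^{\beta_n}\big(K(R^{-n}v)\big)\qquad\text{when }-\de\le K(R^{-n}v)\le h,\quad n\in\mathbb Z.
\end{equation}
The pieces join smoothly, since $A^\beta=\de^3$ near $K=-\de$ and $A^\beta=\de^3/\theta$ near $K=h$. Let $\tau=\tau_\bb$ be given by $d\tau=A\,dK$ and $\tau=0$ at $K=-1$. The function $v^{1+\alpha}\nu$ is periodic in $\log v$. On each period, $v^{\gamma-\alpha}A$ is a member of one compact family of smooth positive functions. So the resulting $(\mu,p)$ belongs to $\cC(\alpha,\gamma)$.

The increment of $\tau$ over the $n$-th piece is at most $CqR^{-n\gamma}$. Together with \eqref{e:Kscale}, this gives
\begin{equation}\label{e:upper}
\tau\le Cq,\qquad K\le h+Cq\qquad\text{for all }v .
\end{equation}
The formula $A=A^{\beta_0}(K)$ holds in the whole range $K\ge-1$, $w\le2$. In that range
\begin{equation}\label{e:range}
0\le\tau\le\de^2\ \text{ if }K\le\tfrac\la5,\qquad A_K=0\ \text{ unless }\tfrac\la5<K<\tfrac1{200},\qquad A=\tfrac{\de^3}\theta\ \text{ if }K\ge\tfrac1{200}.
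\end{equation}
Finally, let $(S\bb)_n=\beta_{n+1}$. Then
\begin{equation}\label{e:tauscale}
\tau_\bb(Rv)=\tau_1+R^{-\gamma}\tau_{S\bb}(v),\qquad \tau_1=\tau_\bb\big|_{K=h-q\la(1-\de)} .
\end{equation}

The state which reproduces itself is as follows.

\begin{definition}\label{d:prep}
Consider a smooth solution of \eqref{e:pot}, even in $y$, defined for $|y|\le43$ on a compact time interval containing $[0,2]$. Write $\Xi_0=\Xi(\cdot,0)$ and $Y_0=\Xi_0''$. The solution is \emph{prepared} if $\Xi_0(0)=0$ and, for $|y|\le43$,
\begin{enumerate}
\item[(H1)] $|Y_0-Y_*|\le\kappa$ and $Y_0\ge-\eta$, with $|Y_0|\le\eta$ for $|y|\le\frac1{10}$;
\item[(H2)] $w\le\eta$ for $t\le0$, and $w\ge-\eta$ at $t=0$;
\item[(H3)] $W\ge\Xi_0-\eta$ for $0\le t\le2$.
\end{enumerate}
\end{definition}

Condition (H3) replaces boundary conditions, and it is all we need to know about the larger scales. The number $\beta_0$ has to match the speed of the colliding fronts. To measure this speed, fix a non-decreasing Lipschitz function $g$ with $g=0$ on $(-\infty,\frac1{20}]$ and $g=1$ on $[\frac1{10},\infty)$, and define the delay
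\begin{equation}\label{e:delay}
\cT[v]=\int\Big[g\big(M(\la,t)\big)-g\big(M(\tfrac\la2,t)\big)\Big]dt,\qquad M(y,t)=\frac1\la\sup_{s\le t}K(v(y,s)).
\end{equation}
The integral is over the whole time interval of the solution, so $\cT$ is invariant under time translations.

\begin{proposition}[One Step of the Hierarchy]\label{p:step}
Every prepared solution satisfies $\la/(2\cT[v])\in[0.9,1.1]$. If moreover $\beta_0=\la/(2\cT[v])$, then there is $t_+\in(0,\frac32)$ such that
\[
\tilde v(y,t)=R^{-1}v(\la y,t_++\theta t),
\]
with suitable potentials, is a prepared solution for the sequence $S\bb$.
\end{proposition}

\section{Continuation and Global Existence}

We begin with the simpler statements. The next proposition collects standard facts in the form needed for general laws.

\begin{proposition}[Local Theory]\label{p:local}
Let $(\mu,p)\in\cC(\alpha,\gamma)$ with $\alpha\ge0$, $\gamma>1$. Data \eqref{e:data} give a unique smooth solution on a maximal interval $[0,T^*)$, on which $v\ge c>0$. If $T^*<\infty$, then $v$ is unbounded. If $T<T^*$ and $\tau_j'\to\tau'$ in $C^\infty_{\rm loc}(0,\infty)$, then the solutions with laws $(\nu,\tau_j)$ and the same data satisfy $v_j\to v$ uniformly for $t\le T$.
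\end{proposition}

\begin{proof}
Local existence and uniqueness hold for all laws which are smooth on $(0,\infty)$ with $\mu>0$, for a time controlled by Sobolev norms of the data and by $\min\rho_0$. See \cite{CDNP} and \cite[Proposition 3.1]{CDS}. Let $\bar v$ be the conserved mean of $v$, and let $e(v)=\int_{\bar v}^v(\tau(s)-\tau(\bar v))\,ds\ge0$. The energy and the Bresch-Desjardins entropy satisfy
\[
\frac d{dt}\int\Big(\frac{u^2}2+e\Big)dy=-\int\nu u_y^2\,dy,\qquad \frac d{dt}\int\Big(\frac{X^2}2+e\Big)dy=-\int AK_y^2\,dy .
\]
So $K_y=u-X$ is bounded in $L^2$. At each time $v=\bar v$ somewhere, so $K$ is bounded. Since $K\to-\infty$ as $v\to0$, we get $v\ge c$.

Next, we have
\begin{equation}\label{e:uX}
u_t=(\nu u_y)_y+A(u-X),\qquad X_t=A(u-X).
\end{equation}
Suppose that $v$ stays in a compact subset of $(0,\infty)$ on a finite time interval. The maximum principle in \eqref{e:uX} bounds $u$ and $X$, and then \eqref{e:Y} bounds $Y$. By \eqref{e:v}, $(K_y)_t=(\nu K_{yy}+\nu Y)_y$, so $K_y$ is H\"older continuous by the De Giorgi-Nash theorem. Hence so is $Y$, by \eqref{e:Y}. Schauder estimates for $K_t=\nu(K_{yy}+Y)$, used alternately with \eqref{e:Y}, now bound all derivatives. Thus the solution can be continued. The same bounds hold for $v_j$, uniformly in $j$, as long as $v_j$ stays in a fixed compact neighborhood of the range of $v$. Compactness and uniqueness give the last assertion.
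\end{proof}

\begin{proof}[Proof of Theorem \ref{t:global}]
Suppose $T^*<\infty$. In this proof constants depend on the solution and the laws. The hypotheses imply $\gamma\ge\alpha$. Since $v\ge c$, \eqref{e:class} gives
\[
A\le Cv^{\alpha-\gamma}\le C,\qquad |A_K|\le Cv^{2\alpha-\gamma}\le Cv .
\]
By \eqref{e:uX}, $u$ and $X$ are bounded. By \eqref{e:Y}, the function $\tilde Y=Y-\int_c^vA\,dv\le Y$ satisfies $\tilde Y_t\le Cv-A\tilde Y$. With $V(t)=\max v(\cdot,t)$, it follows that $Y\le C(1+V+\int_0^tV)$. At a maximum of $v$ we have $K_{yy}\le0$, so \eqref{e:v} gives $V'\le C(1+V+\int_0^tV)$ almost everywhere. Hence $V$ is bounded, contrary to Proposition \ref{p:local}.
\end{proof}

\section{Formation of vacuum}

In this section we prove Proposition \ref{p:step} and then Theorem \ref{t:main}. We write
\[
Z=W-\Xi_0=K+\int_0^t\tau\,ds .
\]
Suppose that $Z\ge-\eta$ at a given $y$ for $0\le t\le T\le2$. Then $K>-1$ there by \eqref{e:upper}, and consequently
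\begin{equation}\label{e:basic}
0\le\tau\le Cq,\qquad Z-Cq\le K\le Z<2 .
\end{equation}
In particular $\Xi$ is non-decreasing in time, and $W_t\ge\nu W_{yy}$.

\subsection{A barrier}

A slowly expanding region does not reach the band, whatever happens at a distance from it.

\begin{lemma}\label{l:shield}
Let $J$ be a compact interval, $J'$ its closed $20$-neighborhood, and $T\le2$. Suppose that $Y_0\le10^{-3}$ and $w(\cdot,0)<\frac14$ on $J'$, and that $Z\ge-\eta$ on $J'\times[0,T]$. Then $K\le Z<0$ on $J\times[0,T]$.
\end{lemma}

\begin{proof}
Define $\zeta\in C^1(\R)$ as follows. It vanishes on $(-\infty,0]$, solves $\zeta''=10^{-3}+\zeta'/\de$ up to the point $\xi_1$ where $\zeta'=\frac14$, and solves $\zeta''=-10^{-3}$ afterwards. Then $\xi_1<1$, $\zeta(\xi_1)\le\de/4$, $\zeta'>\frac15$ on $[\xi_1,20]$, and $\zeta(18)>3$. Let $k$ be the value of $K$ at $w=\frac14$, and put
\[
\bar Z=k+\tfrac18\de t+\zeta(\xi),\qquad \xi=\operatorname{dist}(y,J)+t-2 .
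\]
We have $Z<\bar Z$ at $t=0$ and on $\partial J'$. At a first point of contact $Z_t\ge\de/8+\zeta'$, and $Z_{yy}$ is at most either one-sided second derivative of $\bar Z$. Recall that $Z_t=\nu(Z_{yy}+Y_0)+\tau$.

If $\xi>\xi_1$ at that point, then $Z_{yy}+Y_0\le0$. So $Z_t\le Cq<\frac15$, a contradiction. If $\xi\le\xi_1$, then $\bar Z\le k+\de/2<0$. Since $\bar Z$ increases in time, $K<0$ at this $y$ at all earlier times. By \eqref{e:range}, $k-2\de^2\le K\le k+\de/2$ at the contact, so $\nu=\de$ there. Therefore $Z_t\le2\cdot10^{-3}\de+\zeta'+\de^2$, again a contradiction. Thus $Z<\bar Z$ throughout, and $\bar Z<0$ on $J$.
\end{proof}

\subsection{The convex envelope and its consequences}

From here through Section \ref{ss:impulse} we consider a prepared solution, and $I=[-22,22]$. Lemma \ref{l:shield} with $J=[22,23]$ gives
\begin{equation}\label{e:bdry}
-\eta\le Z<0,\qquad K<0\qquad\text{for }22\le|y|\le23,\quad 0\le t\le2 .
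\end{equation}
Let $\bar\Xi$ be the even function with $\bar\Xi(0)=0$ and $\bar\Xi''=(Y_0)_+\mathbf 1_{\{|y|>1/10\}}$. It is convex and vanishes on $[-\frac1{10},\frac1{10}]$. By (H1) and (Y2),
\[
\bar\Xi=\Xi_0+O(\eta)=2(|y|-1)_++O(\kappa).
\]

Let $\Psi(\cdot,t)$ be the supremum of the affine functions $\ell$ such that $\ell\le W(\cdot,t)$ on $I$ and $\ell(\pm22)\le\Xi_0(22)-\eta$. It is continuous, even and convex in $y$, and affine in $y$ near any interior point where $\Psi<W$. By (H3), $\Psi\ge\bar\Xi-C\eta$. By (H3) and the minimum principle for $W_t\ge\nu W_{yy}$, each such $\ell$ stays below $W$ at later times. Hence $\Psi$ is non-decreasing in time.

Let $t_*$ be the first time in $[0,2]$ at which $W(0,t)=\la/200$, with $t_*=2$ if there is none.

\begin{lemma}\label{l:convex}
On $I\times[0,2]$ we have
\begin{equation}\label{e:conv}
0\le W-\Psi\le C\eta+(t-t_*)_+ .
\end{equation}
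On $I\times[0,t_*]$ we have $K<h$ and
\begin{gather}
W(y,t)\le\tfrac\la{200}+1.91|y|+C\eta,\label{e:chord}\\
W(y,t)\le W(y,t')+C\eta\quad\text{for }t\le t'\le2,\label{e:mono}\\
K\ge\min\{Z,\tfrac\la5\}-C\eta .\label{e:noreturn}
\end{gather}
\end{lemma}

\begin{proof}
Let $F=W-\Psi+\eta y^2-\eta t-(t-t_*)_+$. By (H2) and \eqref{e:bdry}, $W\le\Xi_0$ at $t=0$ and on $\partial I$. So $F<C_1\eta$ there, for some $C_1>22^2$. Suppose that $F$ reaches the value $C_1\eta$ for the first time at $(y,t)$. Then $W>\Psi$ at this point, so $\Psi(\cdot,t)$ is affine nearby and $W_{yy}\le-2\eta$. Since $\Psi$ is non-decreasing, $W_t\ge\eta$, and $W_t\ge1$ if $t>t_*$. On the other hand, by \eqref{e:W},
\[
W_t\le\tau-2\eta\nu .
\]
The right side is less than $1$ in all cases. It is at most $\de^2$ if $K\le0$, and it is negative in the band. So the contact can only occur with $t\le t_*$ and $K>h$.

Thus \eqref{e:conv} holds for $t\le t_*$ as long as $K\le h$ on $I$. For such times \eqref{e:chord} follows from the convexity of $\Psi$, since $\Psi(0,t)\le\la/200$ and $\Xi_0(22)/22\le1.91$. But then
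\[
K\le Z\le\tfrac\la{200}+1.91|y|-2(|y|-1)_++O(\kappa)+C\eta\le1.92<h .
\]
By continuity $K<h$ up to time $t_*$, and so \eqref{e:conv} holds on $[0,2]$. The bound \eqref{e:mono} follows from \eqref{e:conv} and the monotonicity of $\Psi$.

For \eqref{e:noreturn}, fix $(y,t)$. If $K(y,\cdot)<\la/5$ on $[0,t]$, then $K\ge Z-2\de^2$ by \eqref{e:range}. Otherwise let $s\le t$ be the last time at which $K(y,s)\ge\la/5$. Then
\[
K(y,t)=K(y,s)+W(y,t)-W(y,s)-\int_s^t\tau\ge\tfrac\la5-C\eta . \qedhere
\]
\end{proof}

\subsection{Motion of the fronts}

We compare $\Phi=\int_0^tW\,ds$ with the solution of an obstacle problem. For $\frac12\le t\le\frac32$ let
\[
a(t)=\min_{1.1\le y\le22}\Big(y-\sqrt{2t\,\bar\Xi(y)}\Big).
\]
On $[1.1,22]$ the function $\bar\Xi$ is $O(\kappa)$-close to $2(y-1)$ in $C^2$, so $-\sqrt{\bar\Xi}$ is uniformly convex. The minimizer $b(t)$ is therefore unique, increasing and Lipschitz. With $U(t)=-a'(t)=\sqrt{\bar\Xi(b(t))/(2t)}$ we have
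\[
a=1-t+O(\kappa),\qquad b=1+t+O(\kappa),\qquad U=1+O(\kappa),\qquad |U'|\le C .
\]
Define $t_0<t_c$ by $a(t_0)=\frac1{10}$ and $a(t_c)=0$. For $t_0\le t\le t_c$ put
\[
\Phi_*=\begin{cases}\frac12(|y|-a(t))^2,& a(t)\le|y|\le b(t),\\ t\,\bar\Xi(y),&\text{otherwise,}\end{cases}
\qquad
W_*=\partial_t\Phi_*=\begin{cases}U(t)(|y|-a(t)),& a(t)\le|y|\le b(t),\\ \bar\Xi(y),&\text{otherwise.}\end{cases}
\]
The function $\Phi_*$ is $C^1$ with $\partial_y^2\Phi_*\le1$, and $W_*$ is Lipschitz in time with constant $C$. Moreover $\Phi_*\ge t\bar\Xi$. Indeed, for $|y|\ge1.1$ this is the definition of $a$. For $|y|\le0.9$ it follows from $t\bar\Xi''\le1$, and for $0.9\le|y|\le1.1$ we have $\Phi_*\ge0.32>t\bar\Xi$.

\begin{lemma}\label{l:fronts}
We have $|t_*-t_c|\le C\eta$. With $t_-=t_c-2\sqrt\eta$,
\begin{equation}\label{e:Wapprox}
|W-W_*|\le C\sqrt\eta\qquad\text{on }I\times[t_0+\sqrt\eta,\,t_-].
\end{equation}
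\end{lemma}

\begin{proof}
By \eqref{e:pot}, $\Phi_{yy}=w-w(\cdot,0)$. For $t\le t_*$ we have $w\le1$, so (H2) and (H3) give
\begin{equation}\label{e:Philow}
\Phi_{yy}\le1+\eta,\qquad \Phi\ge t\bar\Xi-C\eta .
\end{equation}
The maximum principle on $[a(t),b(t)]$ then yields $\Phi\ge\Phi_*-C\eta$ for $t_0\le t\le\min\{t_*,t_c\}$. We claim that also
\begin{equation}\label{e:Phiup}
\Phi(\cdot,t)\le\Phi_*(\cdot,s)+C\eta\qquad\text{if }s\in[t_0,t_c],\quad 0\le t\le\min\{s,t_*\}.
\end{equation}
Let $y$ maximize $\Phi(\cdot,t)-\Phi_*(\cdot,s)+2\eta y^2$ on $I$. If $y$ is interior, then $\Phi_{yy}\le1-4\eta$ there. So $w\le1-3\eta$ and $K<0$, and \eqref{e:noreturn} gives $Z(y,t)\le C\eta$. By \eqref{e:mono}, $Z(y,\cdot)\le C\eta$ on all of $[0,t]$. If $y\in\partial I$, the same holds by \eqref{e:bdry}. In both cases $\Phi(y,t)\le t\bar\Xi(y)+C\eta\le\Phi_*(y,s)+C\eta$, which proves \eqref{e:Phiup}.

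Suppose $t_*\ge t_c$, and let $b=b(t_c)$, so that $t_c\bar\Xi(b)=b^2/2$. Since $\Phi$ is even, \eqref{e:Philow} and \eqref{e:Phiup} give
\[
(t_*-t_c)\bar\Xi(b)-C\eta\le\Phi(b,t_*)-\tfrac12(1+\eta)b^2\le\Phi(0,t_*)\le C\eta+\tfrac\la{200}(t_*-t_c).
\]
As $\bar\Xi(b)>1$, we get $t_*\le t_c+C\eta$. In particular $t_*<2$ in all cases, so $W(0,t_*)=\la/200$. Since $\Psi$ is even and convex, \eqref{e:conv} and \eqref{e:noreturn} imply
\begin{equation}\label{e:center}
K(y,t_*)\ge\tfrac\la{200}-C\eta>0\qquad\text{for }|y|\le\tfrac1{10}.
\end{equation}
Now suppose $t_*<t_c$, and let $s=\max\{t_*,t_0\}$. By \eqref{e:center}, $\Phi_{yy}(y,t_*)\ge1-2\eta$ for $|y|\le\frac1{10}$. Hence
\[
\tfrac1{200}-C\eta\le\Phi(\tfrac1{10},t_*)\le\tfrac12\big(\tfrac1{10}-a(s)\big)^2+C\eta .
\]
Thus $a(s)\le C\eta$, which means $t_*\ge t_c-C\eta$.

Finally, by \eqref{e:mono}, $W(y,t)$ lies between its averages over $[t-\sqrt\eta,t]$ and $[t,t+\sqrt\eta]$, up to $C\eta$. These averages are difference quotients of $\Phi=\Phi_*+O(\eta)$, and \eqref{e:Wapprox} follows.
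\end{proof}

\subsection{The quantity $Y$ and the new profile}

Set $t_+=t_*+\sqrt\de$. We first show that $Y$ cannot change much during the collision.

\begin{lemma}\label{l:Y}
For $y\in I$ and $s,t\in[0,t_+]$,
\begin{equation}\label{e:Ylip}
w\le1+C_R\sqrt\de,\qquad |Y(y,t)-Y(y,s)|\le C_R(|t-s|+\de).
\end{equation}
Moreover, $\tilde Y=Y-\int_{v(y,0)}^{v(y,t)}A\,dv$ satisfies
\begin{equation}\label{e:Ytilde}
|\tilde Y-Y|\le C_R\de,\qquad \big|\tilde Y_t+A\tilde Y-A_K(u-X)^2\big|\le C_R\de .
\end{equation}
\end{lemma}

\begin{proof}
We argue on the largest initial subinterval of $[0,t_+]$ on which $w\le2$ in $I$. There $A=A^{\beta_0}\le C_R$. Since $dv=\de\,dK$ in the band and $A\le\de^3/\theta$ outside it, \eqref{e:Ytilde} follows from \eqref{e:Y}.

The function $\Psi$ is even and convex, with $\Psi\ge\bar\Xi-C\eta$ and $\Psi(22,t)\le\Xi_0(22)$. Its increments over intervals of a given length are largest at the ends of $I$. Together with \eqref{e:bdry} and \eqref{e:conv}, this gives $|W(y,t)-W(z,t)|\le C(|y-z|+\eta)$ for $|y|,|z|\le23$. Gr\"onwall's inequality for $\Xi_t=\tau$, where $\tau$ is a $C_R$-Lipschitz function of $K=W-\Xi$, then gives
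\[
|K(y,t)-K(z,t)|\le C_R(|y-z|+\eta).
\]
Choose $r=r(R)<1$ so that the right side is at most $\la/40$ for $|y-z|\le r$.

We claim that $|u(y,t)|\le C_R$ whenever $\la/5\le K(y,t)\le1$. Since $K(y,0)<0$, there is a last time $s<t$ with $K(y,s)\notin(\frac\la{10},\frac32)$. The solution lies in the band on $[y-r,y+r]\times[s,t]$. On $[y-r,y+r]$ the difference $v(\cdot,t)-v(\cdot,s)$ has a constant sign and size at least $\de\la/20$. Testing $v_t=W_{yy}$ with a bump function and using $|W|\le C$, we find $t-s\ge\de/C_R$. On this rectangle $\de W_t=W_{yy}+\de\tau$. The claim follows from the interior gradient estimate for the heat equation in the time variable $t/\de$.

The claim covers all points where $A_K\ne0$. Since $|\Xi|\le C$, interpolation gives $X^2\le C(1+\max_I|Y|)$. So \eqref{e:Ytilde} yields $|\tilde Y_t|\le C_R(1+\max_I|\tilde Y|)$. Therefore $|Y|+|\tilde Y_t|\le C_R$, which proves the second bound in \eqref{e:Ylip}. Finally, $w\le1$ for $t\le t_*$ and on $\partial I$. The maximum principle for \eqref{e:v} gives $w\le1+C_R\sqrt\de<2$. So the subinterval is all of $[0,t_+]$.
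\end{proof}

We now look at the region $|y|\le200\la$. Write $U_c=U(t_c)$ and $t_1=t_c-400\la$. Here $W_*(\cdot,t_1)=0$, so \eqref{e:mono} and \eqref{e:Wapprox} give
\begin{equation}\label{e:early}
K\le Z\le C\sqrt\eta\qquad\text{for }0\le t\le t_1 .
\end{equation}
By \eqref{e:range} and \eqref{e:basic}, it follows that $|\Xi|\le Cq\la$ up to time $t_-$. Since $a(t)=U_c(t_c-t)+O(\la^2)$ on $[t_1,t_-]$ and $\la\le q$, \eqref{e:Wapprox} becomes
\begin{equation}\label{e:Kapprox}
K=U_c\big(|y|+U_c(t-t_c)\big)_++O(q\la)\qquad\text{for }t_1\le t\le t_- .
\end{equation}
The integrand in \eqref{e:delay} vanishes for $t\le t_1$ by (H2) and \eqref{e:early}. It vanishes for $t\ge t_-$, because both values of $M$ then exceed $\frac1{10}$. In between, by \eqref{e:Kapprox}, its two terms are translates of one another by the time $\la/(2U_c)$, up to $O(q)$. Hence
\begin{equation}\label{e:speed}
\frac{\la}{2\cT[v]}=U_c+O(q).
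\end{equation}
This proves the first assertion of Proposition \ref{p:step}. From now on we assume $\beta_0=\la/(2\cT[v])$.

\begin{lemma}\label{l:profile}
For $|y|\le200\la$ and $t_*\le t\le t_+$,
\[
\Big|\frac\la qY(y,t)-Y_*\Big(\frac y\la\Big)\Big|\le Cq,\qquad Y\ge-2\eta,\qquad\text{and}\qquad |Y|\le2\eta\ \text{ if }|y|\le\tfrac\la{10}.
\]
\end{lemma}

\begin{proof}
Suppose that $t\le t_-$ and $K(y,t)\ge\la/5$. Then $t\ge t_1$ and $W_*(y,t)\ge\la/6$. On the rectangle $|z-y|\le\la/10$, $t-\de\le s\le t$, the function $W(z,s)$ is within $C\sqrt\eta$ of $W_*(z,t)$, which is affine in $z$ and at least $\la/20$. By Lemma \ref{l:convex} the solution lies in the band there. The interior gradient estimate, applied to $W(z,s)-W_*(z,t)$, gives $|u(y,t)-\partial_yW_*(y,t)|\le C_R\sqrt\eta$. Thus
\begin{equation}\label{e:uapprox}
|u|=U_c+O(\la)\qquad\text{wherever }A_K\ne0,\quad t\le t_- .
\end{equation}

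By (H1), \eqref{e:early} and \eqref{e:Ytilde}, we have $|Y|\le2\eta$ at time $t_1$. The interval $[t_1,t_-]$ has length $O(\la)$, while $A\le Cq/\la$ and $|A_K|\le Cq/\la^2$. As long as $|X|\le1$ on $|y|\le200\la$, \eqref{e:Ytilde} and \eqref{e:uapprox} give $|Y|\le Cq/\la$. Since $X$ is odd, this in turn gives $|X|\le Cq$. So both bounds hold up to $t_-$. We integrate \eqref{e:Ytilde} once more, using \eqref{e:Kapprox} and $\beta_0=U_c+O(q)$:
\[
Y(y,t_-)=\frac{qU_c^2}{\beta_0\la^2}\int_{t_1}^{t_-}Y_*'\Big(\frac{(|y|+U_c(t-t_c))_+}{\la}\Big)dt+O\Big(\frac{q^2}\la\Big)=\frac q\la\Big(Y_*\Big(\frac y\la\Big)+O(q)\Big).
\]
Since $t_+-t_-\le C\sqrt\eta$, the first claim follows from \eqref{e:Ylip}. By (Y1), it implies $Y>0$ for $\la/3\le|y|\le200\la$.

For $|y|\le\la/3$ and $t\le t_*$, \eqref{e:chord} gives $K\le0.65\la<0.9\beta_0\la$. So $A_K\ge0$ by (Y1), and \eqref{e:Ytilde} gives $Y(y,t_*)\ge-\eta-C_R\de$. For $|y|\le\la/10$ and $t\le t_*$, \eqref{e:chord} gives $K\le\la/5$. So $A_K=0$ and $|Y(y,t_*)|\le\eta+C_R\de$. By \eqref{e:Ylip}, $Y$ changes by at most $C_R\sqrt\de$ on $[t_*,t_+]$, which completes the proof.
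\end{proof}

\subsection{The impulse and its consequences}\label{ss:impulse}

It remains to obtain (H3) at the next level. Let $I_1=[-1.98,1.98]$. Define
\[
G(y)=\Xi(y,t_*)+\eta\big(y^2-(200\la)^2\big)\qquad\text{for }|y|\le43\la,
\]
and extend $G$ to $I_1$ by its tangent lines at $\pm43\la$.

\begin{lemma}\label{l:G}
The function $G$ is convex, and $-\eta\le G\le\min\{3q|y|,\ \Xi(y,t_*)\}$ on $I_1$.
\end{lemma}

\begin{proof}
By Lemma \ref{l:profile}, the expression defining $G$ is convex on $|y|\le200\la$. So $G$ is convex, and $G\le\Xi(\cdot,t_*)$ on that interval. We have $0\le\Xi(0,t_*)\le2\de^2$, so $-\eta\le G(0)\le0$. Also $G'(43\la)=q(2+O(\kappa)+O(q))\le3q$. Thus $-\eta\le G\le3q|y|$.

It remains to show that $\Xi(y,t_*)\ge3q|y|$ for $|y|\ge200\la$. For $|y|\ge1.1$ this follows from $\Xi\ge\Xi_0\ge0.19$. Let $200\la\le|y|\le1.1$ and $d=\min\{|y|,\frac1{10}\}$. For $t_c-d/2\le t\le t_c-d/4$ we have $a(t)\le0.51d$, and \eqref{e:Wapprox} gives $Z(y,t)\ge0.4d$. If $\Xi(y,t_*)-\Xi_0(y)\le0.1d$, then $K\ge0.3d\ge60\la$ at these times, so $\tau\ge900q$ by (Y3). In either case
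\[
\Xi(y,t_*)-\Xi_0(y)\ge\min\{0.1d,\ 225qd\}\ge20q|y| .
\]
Since $\Xi_0\ge-C\eta$, the lemma follows.
\end{proof}

\begin{lemma}\label{l:impulse}
We have $K(\cdot,t_+)>0$ on $I_1$. With $\tau_1$ as in \eqref{e:tauscale},
\begin{equation}\label{e:release}
W\ge h+G-\de+(\tau_1-\de^2)(t-t_+)\qquad\text{on }I_1\times[t_+,2].
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{e:Wapprox} at time $t_-$ and by \eqref{e:mono}, $W\ge0.998|y|-C\sqrt\eta$ on $I_1\times[t_*,2]$. Hence, for $t_*\le t\le2$,
\begin{equation}\label{e:outer}
W\ge1.97\ \text{ on }\partial I_1,\qquad K\ge Z-Cq\ge\tfrac1{100}-Cq\ge\tfrac1{200}\ \text{ for }\tfrac1{10}\le|y|\le1.98 .
\end{equation}
For $|y|\le\frac1{10}$ and $t_*\le t\le t_+$, \eqref{e:center} and \eqref{e:mono} give $K\ge\la/200-C\eta-\sqrt\de$. So $K>0$ on $I_1\times[t_*,t_+]$.

On this rectangle we compare $W$ with
\[
h+G-E,\qquad E=4e^{-(t-t_*)/(5\de)}\cos(y/2).
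\]
This function is less than $1.97$ everywhere, and at time $t_*$ it is less than $-\frac1{10}$. So it lies below $W$ on the parabolic boundary. At a first contact we have $W_t\le E/(5\de)$, and $W_{yy}\ge E/4$ because $G$ is convex. Moreover, at that point
\[
0<K=W-\Xi<h+G-\Xi(\cdot,t_*)\le h .
\]
So $\nu=1/\de$, and \eqref{e:W} gives $W_t\ge E/(4\de)$. This is a contradiction, and we conclude that $W(\cdot,t_+)\ge h+G-\de$ on $I_1$.

By \eqref{e:outer}, the convexity of $G$ and the minimum principle, this inequality persists for $t_+\le t\le2$. So $K\ge h-Cq$ for $|y|\le\frac1{10}$, and by \eqref{e:outer}, $K\ge\frac1{200}$ on all of $I_1\times[t_+,2]$. By \eqref{e:range} and the monotonicity of $\tau$, we have $\tau\ge\tau_1-\de^2$ there. The right side of \eqref{e:release} is at most $h+Cq<1.97$. Another application of the minimum principle to \eqref{e:W} gives \eqref{e:release}.
\end{proof}

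\begin{proof}[Proof of Proposition \ref{p:step}]
The first assertion is \eqref{e:speed}, and $t_+=1+O(\kappa)<\frac32$. Set
\[
\tilde\Xi(y,t)=\frac{\Xi(\la y,t_++\theta t)-\Xi(0,t_+)-\tau_1\theta t}{q\la},\qquad \tilde W=\tilde\Xi+K(\tilde v).
\]
By \eqref{e:scales}, \eqref{e:Kscale} and \eqref{e:tauscale}, $(\tilde v,\tilde W,\tilde\Xi)$ solves \eqref{e:pot} for the sequence $S\bb$. Its time interval contains $[0,2]$, since $t_++2\theta\le2$.

We have $\tilde\Xi_0''(y)=(\la/q)Y(\la y,t_+)$ and $\la/q\le1/R$. So (H1) follows from Lemma \ref{l:profile}. Next, $\tilde w=(w-1)/R$. We have $w\le1+C_R\sqrt\de$ for all $t\le t_+$ by (H2) and Lemma \ref{l:Y}, and $w\ge1-h\de$ at time $t_+$ by Lemma \ref{l:impulse}. This gives (H2). Finally, $\Xi(\cdot,t_+)\le\Xi(\cdot,t_*)+\sqrt\de$. So for $|y|\le43$ and $0\le t\le2$, \eqref{e:release} gives
\[
\tilde W-\tilde\Xi_0=\frac{W(\la y,t_++\theta t)-h-\tau_1\theta t-\Xi(\la y,t_+)}{q\la}-\de\ge-\frac{200^2\la}{q}\,\eta-C_R\sqrt\de\ge-\eta ,
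\]
which is (H3).
\end{proof}

\subsection{Initial data: closing the argument}

We work on the circle of mass $2P$, with $P=10^4$. Choose a smooth, even, $2P$-periodic $\Xi_0$ which equals $\Xi_*$ on $[-43,43]$, with $Y_0>0$ on $[43,44]$ and $|Y_0|\le10^{-3}$ on $[43,P]$. Let $\phi$ be smooth, even and periodic, with $0\le\phi\le1$, $\phi=0$ on $[0,43]$ and $\phi=1$ on $[44,P]$. Let $k_1\in(-\de,0)$ be the value of $K$ at $w=\frac15$. Define the data by
\begin{equation}\label{e:init}
K(v_0)=-\de+(k_1+\de)\phi,\qquad W_0=\Xi_0+K(v_0),\qquad u_0=W_0' .
\end{equation}
They are smooth and non-vacuous, and they do not depend on $\bb$. By uniqueness, $v$ and $W$ remain even.

\begin{lemma}\label{l:start}
Let $\bb\in\cB$. If the solution with data \eqref{e:init} is smooth on $[0,2]$, then it is prepared.
\end{lemma}

\begin{proof}
Only (H3) needs proof. We show that $W>W_0-\de(1+t)/100$ on the whole circle. Up to a first contact we have $Z\ge-2\de\ge-\eta$, so $\tau\ge0$. At the contact $W_t\le-\de/100$ and $W_{yy}\ge W_0''$.

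If the contact occurs at $|y|\le44$, then $W_0''\ge0$ because $\de$ is small. So $W_t\ge0$, a contradiction. If it occurs in $J=[44,2P-44]$, then Lemma \ref{l:shield} shows that $K<0$ there up to that time. By \eqref{e:range}, $k_1-\de/25\le K\le k_1$ at the contact, so $\nu=\de$. Then $W_t\ge-10^{-3}\de$, again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Suppose that for every $\bb\in\cB$ the solution $v_\bb$ with data \eqref{e:init} is smooth on $[0,2]$. For $n\ge0$, let $\cT_n(\bb)$ be the delay \eqref{e:delay} of the function
\[
v_{\bb,n}(y,t)=R^{-n}v_\bb(\la^ny,\theta^nt),\qquad 0\le t\le2\theta^{-n}.
\]
Let $\hat\cT_n(\bb)$ be the point of $[\la/2.2,\la/1.8]$ nearest to $\cT_n(\bb)$. Define $\mathcal F:\cB\to\cB$ by
\[
\mathcal F(\bb)_n=\frac\la{2\hat\cT_n(\bb)}\quad\text{for }n\ge0,\qquad \mathcal F(\bb)_n=1\quad\text{for }n<0 .
\]
In the product topology $\cB$ is compact and convex, and convergence of $\bb$ implies convergence of $\tau_\bb$ in $C^\infty_{\rm loc}$. By Proposition \ref{p:local}, $\mathcal F$ is continuous. By the Schauder-Tychonoff theorem it has a fixed point $\bb$.

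For this $\bb$, we claim that each $v_{\bb,n}$ is, after a translation in time, a prepared solution for $S^n\bb$. For $n=0$ this is Lemma \ref{l:start}. Suppose it holds for $n$. The first part of Proposition \ref{p:step} gives $\hat\cT_n=\cT_n$, so $\beta_n=\la/(2\cT_n)$. The second part then gives the claim for $n+1$. By (H2),
\[
\sup_{0\le t\le2}v_\bb(0,t)\ge R^n\Big(\frac1{R-1}-\eta\Big)\qquad\text{for every }n,
\]
which contradicts smoothness on $[0,2]$.

Hence $T^*\le2$ for some $\bb\in\cB$. The corresponding laws belong to $\cC(\alpha,\gamma)$. By Proposition \ref{p:local}, $v$ is bounded below but not above on $[0,T^*)$. Returning to Eulerian variables, we obtain the theorem.
\end{proof}

\end{document}
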